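# Proper holomorphic maps between irreducible bounded symmetric domains of higher rank: existence and sharp rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(\Omega,\Omega')$ of irreducible bounded symmetric domains, with $\operatorname{rank}\Omega\ge2$, for which a proper holomorphic map $\Omega\to\Omega'$ exists. We also settle the cases of the small rank difference problem left open by Kim, Mok and Seo, and find the exact rigidity range for maps between type I domains. No boundary regularity is assumed. The main tool is a Levi form dimension count combined with the Hopf lemma, following an idea of Gao.

## 1. Introduction

Write $\mathrm I_{r,s}$, $\mathrm{II}_n$, $\mathrm{III}_n$ for the operator-norm unit balls of $r\times s$, skew-symmetric and symmetric matrices. Write $\mathrm{IV}_n$ for the Lie ball, and $\mathrm V$, $\mathrm{VI}$ for the exceptional domains of dimensions 16 and 27. Recall that $\mathrm I_{2,2}\cong\mathrm{IV}_4$ and $\mathrm{II}_4\cong\mathrm{IV}_6$. Throughout, $\Omega$ is irreducible of rank at least 2, and "proper" means proper and holomorphic. Pairs of integers are compared componentwise.

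### Previous results

Tsai [Ts] proved that if $f:\Omega\to\Omega'$ is proper and $\operatorname{rank}\Omega'\le\operatorname{rank}\Omega$, then the ranks are equal and $f$ is a totally geodesic embedding.

For type I domains, Tu [Tu], Mok [M] and Ng [N] obtained nonexistence and rigidity results with positive rank difference. Following Kim–Zaitsev [KZ], Chan [C] conjectured that a proper map $\mathrm I_{r,s}\to\mathrm I_{r',s'}$, $r\le s$, is of diagonal type if $r'<s$ and either $r'<2r-1$ or $s'<2s-1$. He proved the first case, and Huang–Lu–Tang–Xiao [HLTX] completed the proof. This decides existence when both domains are of type I.

For the other types, the strongest results I know are those of Kim–Mok–Seo [KMS, Theorems 1.2 and 1.3]. They assume
$$2\le\operatorname{rank}\Omega'<2\operatorname{rank}\Omega-1.\tag{1}$$
They prove that there is no proper map of types I→III, II→I or II→III. For equal types and for III→I, they prove that every proper map *splits*. This means that it has the form $\imath\circ(F_1,F_2)$, where $F_1:\Omega\to\Omega_1'$ and $\imath:\Omega_1'\times\Omega_2'\to\Omega'$ are holomorphic totally geodesic embeddings and $F_2$ is holomorphic. They explicitly leave I→II and III→II open.

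### New results

**Theorem A (existence).** A proper map from $\Omega$ to a domain of type I, II or III exists if and only if the condition in the table holds.

| $\Omega$ | to $\mathrm I_{r',s'}$, $r'\le s'$ | to $\mathrm{II}_m$ | to $\mathrm{III}_m$ |
|---|---|---|---|
| $\mathrm I_{r,s}$, $2\le r\le s$ | $(r',s')\ge(r,s)$ | $m\ge r+s$ | $m\ge r+s-1$ |
| $\mathrm{II}_n$, $n\ge5$ | $r'\ge n-1$ | $m\ge n$ | $m\ge 2n-3$ |
| $\mathrm{III}_n$, $n\ge2$ | $r'\ge n$ | $m\ge 2n$ | $m\ge n$ |
| $\mathrm{IV}_n$, $n\ge3$ | $r'\ge\lceil n/2\rceil$ | $m\ge2\lceil (n+2)/4\rceil$ | $m\ge n-1$ |
| $\mathrm V$ | $r'\ge11$ | $m\ge22$ | $m\ge11$ |
| $\mathrm{VI}$ | $r'\ge17$ | $m\ge34$ | $m\ge17$ |

A proper map $\mathrm{IV}_n\to\mathrm{VI}$ exists if and only if $n\le18$. In every other case with target of type IV, V or VI, a proper map exists if and only if a holomorphic totally geodesic embedding exists. Such embeddings are classified in [I, Sa].

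The entry I→I was known, as was the bound for II→I with $n$ even. The entry II→II and the row III follow from dimension and rank. Theorem A decides all pairs, with no restriction on the ranks.

The last column reads $m\ge\operatorname{genus}(\Omega)-1$. Composing maps gives a new monotonicity law: *if $\Omega'$ is irreducible and a proper map $\Omega\to\Omega'$ exists, then $\operatorname{genus}\Omega\le\operatorname{genus}\Omega'$.*

Call a map $f$ between type I domains *diagonal* if $f$ or $f^\top$ equals $\operatorname{diag}(Z,f_2(Z))$ up to a target automorphism. Call a map from type I or III to type II *diagonal* if it equals
$$\operatorname{diag}\left(\begin{pmatrix}0&Z\\-Z^\top&0\end{pmatrix},f_2(Z)\right)$$
up to a target automorphism. In both cases $f_2$ is holomorphic and may have no rows or no columns.

**Theorem B (sharp rigidity).** Let $2\le r\le s$.

(a) Every proper map $\mathrm I_{r,s}\to\mathrm I_{r',s'}$ is diagonal if and only if $(r',s')$ is not $\ge$ any of
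$$(2r-1,2s-1),\qquad(r+s-1,r+s-1),\qquad(2s-1,2r-1).$$

(b) For $s\ge3$, every proper map $\mathrm I_{r,s}\to\mathrm{II}_m$ is diagonal if and only if $m\le2(r+s)-3$.

(c) For $n\ge3$, every proper map $\mathrm{III}_n\to\mathrm{II}_m$ is diagonal if and only if $m\le4n-3$.

Part (a) replaces the hypothesis $r'<s$ of [KZ, HLTX] by the optimal one, $r'<r+s-1$.

**Corollary C.** Under (1), every proper map between irreducible bounded symmetric domains splits.

*Proof.* By Tsai's theorem we may assume $\operatorname{rank}\Omega'>\operatorname{rank}\Omega=q$. Then $q\ge3$, and $\Omega'$ is of type I, II or III. Theorem A excludes $\Omega=\mathrm{VI}$. For I→II and III→II, (1) gives $m\le4q-3$, so Theorem B applies. The other cases are in [KMS]. ∎

### Method

Gao [G] studies maps that are holomorphic past the boundary and preserve Shilov boundaries. A Levi form identity produces mutually orthogonal subspaces whose dimensions can be counted, and the Hopf lemma controls the kernel of the normal derivative.

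A proper map need not extend to the boundary or preserve Shilov boundaries. We therefore apply Gao's scheme to the induced map on the manifold of maximal boundary faces. Using the radial limits and moduli maps of Mok–Tsai [MT], we show that this map is real-analytic off a null set. The second-order step in §6 is a version of the CR Gauss equation argument of [H, BEH].

## 2. Preliminaries

### The source

We use standard facts about Jordan triples [L]. The domain $\Omega$ is the unit ball of the spectral norm in a simple Jordan triple $J$. For matrices the product is $\{x,y,z\}=\frac12(xy^*z+zy^*x)$.

Let $M$ be the compact connected manifold of minimal tripotents. Let $(\cdot|\cdot)$ be the invariant inner product for which they are unit vectors. For $e\in M$ we have the Peirce decomposition
$$J=\mathbb Ce\oplus N\oplus J_e$$
into the eigenspaces of $\{e,e,\cdot\}$ with eigenvalues $1,\frac12,0$. Put $\Omega_e=\Omega\cap J_e$ and $p=\dim N=\operatorname{genus}(\Omega)-2$. Then $T_eM=i\mathbb Re\oplus N$, and $\zeta e+t\in\Omega$ for $|\zeta|<1$ and $t\in\Omega_e$.

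For $t\in J_e$ define the antilinear operator $\varphi_tv=2\{e,v,t\}$ on $N$. It is linear in $t$, and
$$(\varphi_tv|u)=(\varphi_tu|v),\qquad\varphi_t\varphi_{t'}v=2\{t,t',v\},\qquad\|\varphi_t\|=\|t\|.$$
Let $\mathcal A$ be the unital algebra generated by the $\varphi_t\varphi_{t'}$. The Peirce decompositions are as follows.

| $\Omega$ | $J_e$ | $N$ | $\varphi_t$ | $\mathcal A$ |
|---|---|---|---|---|
| $\mathrm I_{r,s}$ | $M_{r-1,s-1}$ | $N'\oplus N''$ | $(b,c)\mapsto(c^*t,tb^*)$ | $\operatorname{End}N'\oplus\operatorname{End}N''$ if $s\ge3$ |
| $\mathrm{II}_n$ | $\mathrm{Skew}_{n-2}$ | $\mathbb C^{n-2}\otimes\mathbb C^2$ | $(b_1,b_2)\mapsto(t\bar b_2,-t\bar b_1)$ | $\operatorname{End}\mathbb C^{n-2}\otimes1$ |
| $\mathrm{III}_n$ | $\mathrm{Sym}_{n-1}$ | $\mathbb C^{n-1}$ | $v\mapsto t\bar v$ | $\operatorname{End}N$ |
| $\mathrm{IV}_n$ | $\mathbb C$ | $\mathbb C^{n-2}$ | $v\mapsto t\bar v$ | $\mathbb C$ |

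Here $N'$ consists of rows $b\in\mathbb C^{s-1}$ and $N''$ of columns $c\in\mathbb C^{r-1}$.

For V, $J_e=\mathbb C^5$ and $N=\Lambda^2\mathbb C^5$. For VI, $\Omega_e=\mathrm{IV}_{10}$ and $N$ is the 16-dimensional half-spin module. The span of the operators $\{t,t',\cdot\}$ contains $\mathfrak{sl}_5$, respectively $\mathfrak{so}_{10}$, acting irreducibly. So $\mathcal A=\operatorname{End}N$ in both cases. In every case, no nonzero $v$ is killed by all $\varphi_t$.

**Lemma 1.** Let $N_1\perp N_2$ be subspaces of $N$ with $\varphi_tN_1\subset N_2$ and $\varphi_tN_2\subset N_1$ for all $t$. Then one of the following holds:

- $N_1=N_2=0$;
- $\Omega$ is of type I and $\{N_1,N_2\}=\{N',N''\}$;
- $\Omega$ is of type II or IV and $\dim N_1=\dim N_2\le p/2$.

For $\mathrm I_{2,2}$, one of the first two holds.

*Proof.* Both spaces are $\mathcal A$-modules, and if one is zero then so is the other. Otherwise both are nonzero and proper. The description of $\mathcal A$ then gives the claim, except in type IV and for $\mathrm I_{2,2}$. In those cases $N_2=\varphi_1N_1$, so the dimensions agree. For $\mathrm I_{2,2}$, a generator $v=(b,c)$ of $N_1$ satisfies $0=(v|\varphi_1v)=2bc$. ∎

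### The target

Give $E'=\mathbb C^{r'}\oplus\mathbb C^{s'}$ the form $\langle(a,b),(c,d)\rangle=ac^*-bd^*$. For an $r'\times s'$ matrix $Z$ put
$$\Gamma(Z)=\{(a,aZ)\},\qquad\text{so that}\qquad\Gamma(Z)^\perp=\{(bZ^*,b)\}.$$
If $\|Z\|\le1$, these spaces are positive and negative semidefinite respectively. Their common radical is $\{(a,aZ):|aZ|=|a|\}$.

We regard $\mathrm{II}_m$ and $\mathrm{III}_m$ as closed submanifolds of $\mathrm I_{m,m}$. Put $j(a,b)=(\varepsilon\bar b,\bar a)$, with $\varepsilon=-1$ for II and $\varepsilon=1$ for III. Then $j^2=\varepsilon$ and $\langle jx,jy\rangle=-\langle y,x\rangle$. On the closure of the domain, $j\Gamma(Z)=\Gamma(Z)^\perp$. The bilinear form $\langle x,jy\rangle$ is symmetric for II and symplectic for III.

## 3. The boundary map and its Levi identity

Let $\mathcal Y$ be the complex manifold of affine subspaces $z+J_e$, with $z\in J$ and $e\in M$. It has dimension $2p+1$. It is Zariski open in the flag manifold of maximal characteristic subspaces of the compact dual of $\Omega$. Let $\mathcal D\subset\mathcal Y$ be the connected open set of subspaces that meet $\Omega$. We use the following theorem of Mok–Tsai ([MT]; see also [KMS, §2.1]):

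> Every meromorphic function on $\mathcal D$ extends to a rational function on $\mathcal Y$.

Embed $M$ in $\mathcal Y$ by $e\mapsto e+J_e$. Tangent vectors to $\mathcal Y$ at $e$ are affine maps $e+J_e\to J/J_e$. For $v\in N$, the derivation $2(\{v,e,\cdot\}-\{e,v,\cdot\})$ sends $e$ to $v$ and $t\in J_e$ to $-\varphi_tv$. So the real tangent vector $v\in T_eM$ is the affine map $e+t\mapsto v-\varphi_tv$.

Split this vector in $\mathbb C\otimes T_eM$ as $\partial_v+\bar\partial_v$, with the parts linear and antilinear in $v$. Let $T$ be the vector field $e\mapsto ie$ on $M$. The corresponding affine maps are
$$T=ie,\qquad\partial_v=v,\qquad\bar\partial_v=(e+t\mapsto-\varphi_tv).$$
Hence $\mathbb C\otimes T_eM\to T_e\mathcal Y$ is an isomorphism, so $M$ is maximally totally real in $\mathcal Y$. Real-analytic functions on $M$ therefore have unique local holomorphic extensions, and proper analytic subsets meet $M$ in null sets.

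Let $C_z=\{y\in\mathcal Y:z\in y\}$. Its tangent vectors are those that vanish at $z$. Thus
$$T_eC_{e+t}=\{\bar\partial_v+\partial_{\varphi_tv}:v\in N\}.\tag{2}$$

For the rest of this section, $f:\Omega\to\mathrm I_{r',s'}$ is proper. For $x\in E'$ write $x^\flat=\langle\cdot,x\rangle$.

**Proposition 2.** There is a set of full measure of *good* points $e\in M$ with the following properties.

(i) The limit $f_e(t)=\lim_{\rho\uparrow1}f(\rho e+t)$ exists locally uniformly on $\Omega_e$. The radical $K=K(e)$ of $W_t=\Gamma(f_e(t))$ is nonzero and independent of $t$.

(ii) Near $e$, the spaces $K$ at good points are the fibres of a real-analytic subbundle of $M\times E'$, again denoted $K$.

(iii) Let $\kappa$ be a real-analytic section of $K$, and extend $\kappa$ and $\kappa^\flat$ holomorphically to a neighbourhood of $e$ in $\mathcal Y$. For $y$ near $e$ and $z\in y\cap\Omega$, the space $\Gamma(f(z))$ contains $\kappa(y)$ and is annihilated by $\kappa^\flat(y)$. For $y\in C_{e+t}$ near $e$, the same holds for $W_t$.

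*Proof.* For $y\in\mathcal D$ put
$$A(y)=\bigcap_{z\in y\cap\Omega}\Gamma(f(z)),\qquad B(y)=\bigcap_{z\in y\cap\Omega}\operatorname{Ann}\Gamma(f(z)).$$
Since $y\cap\Omega$ is connected, $(a,b)\in A(y)$ means that all Taylor coefficients of $(af-b)|_y$ at one point vanish. Locally this is a countable system of linear equations depending holomorphically on $y$. The same is true of $B$.

Off a proper analytic set $\Sigma\subset\mathcal D$, both systems have constant rank. Their kernels define meromorphic maps from $\mathcal D$ to Grassmannians. By Mok–Tsai these extend to rational maps $\tilde A,\tilde B$ on $\mathcal Y$, which are holomorphic at almost every point of $M$. By continuity, $\tilde A\subset A$ and $\tilde B\subset B$ at all points of $\mathcal D$ where they are holomorphic.

The manifold $\{\frac12e+J_e:e\in M\}$ is also maximally totally real. So for almost every $e$, the disc $\zeta\mapsto\zeta e+J_e$ is not contained in $\Sigma$. Along such a disc, the coefficients of our systems are bounded holomorphic functions of $\zeta$. They have radial limits almost everywhere. A minor that is not identically zero has nonzero radial limits almost everywhere. The limiting systems therefore have the generic ranks.

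Apply Fubini's theorem to the circle action on $M$. For almost every $e$, the limit $f_e$ exists and
$$\tilde A(e)=\bigcap_tW_t,\qquad\tilde B(e)=\bigcap_t\operatorname{Ann}W_t.$$

Properness gives $\|f_e(0)\|=1$. If $|af_e(t)|=|a|$ for one $t$, then $af_e$ is constant by the maximum principle. This proves (i), and shows that
$$K(e)=\{x\in\tilde A(e):x^\flat\in\tilde B(e)\}.$$
The right side is a real-analytic bundle off a closed null set, which proves (ii).

By total reality, the extensions satisfy $\kappa\in\tilde A$ and $\kappa^\flat\in\tilde B$. This gives the first part of (iii). For the second, apply the first to $y+(\rho-1)e$ and $z=\rho e+t$, and let $\rho\uparrow1$. ∎

Fix a good point $e$ and put $k=\dim K$. Then $K^\perp/K=E_+\oplus E_-$, where
$$E_+=W_0/K,\qquad E_-=W_0^\perp/K.$$
These are Hilbert spaces for $\pm\langle\cdot,\cdot\rangle$, of dimensions $r'-k$ and $s'-k$. The space $W_t/K$ is the graph of a strict contraction $g(t):E_+\to E_-$, holomorphic in $t$. Define
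$$\alpha(v)\kappa=\bar\partial_v\kappa\bmod K,\qquad\beta(v)\kappa=\partial_v\kappa\bmod K,\qquad h(\kappa)=i\langle T\kappa,\kappa\rangle.$$
These depend only on the value of $\kappa$ at $e$. The form $h$ is real because $\langle\kappa,\kappa\rangle=0$ on $M$.

**Proposition 3.** The maps $\alpha(v)$ and $\beta(v)$ take values in $E_+$ and $E_-$ respectively. Moreover,
$$g(t)\alpha(v)=\beta(\varphi_tv),\qquad g(t)^*\beta(v)=\alpha(\varphi_tv),\tag{3}$$
$$\|\alpha(v)\kappa\|^2+\|\beta(v)\kappa\|^2=|v|^2h(\kappa),\tag{4}$$
and $h$ is positive definite on $K$.

*Proof.* Differentiate Proposition 2(iii) along the vectors (2). Since $\flat$ is antilinear, this gives
$$(\bar\partial_v+\partial_{\varphi_tv})\kappa\in W_t,\qquad(\partial_v+\bar\partial_{\varphi_tv})\kappa\in W_t^\perp.$$
The case $t=0$ is the first assertion, and the general case is (3).

*The Levi identity.* Extend $v$ to a local section of the bundle $N$, and put $X=\partial_v$. We have $\langle X\kappa,\kappa\rangle=\langle\bar X\kappa,\kappa\rangle=0$ at good points, hence everywhere near $e$. Differentiating gives
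$$\langle[X,\bar X]\kappa,\kappa\rangle=\langle X\kappa,X\kappa\rangle-\langle\bar X\kappa,\bar X\kappa\rangle=-\|\beta(v)\kappa\|^2-\|\alpha(v)\kappa\|^2.$$
The form $\theta=\operatorname{Im}(dz|z)$ on $M$ has kernel $N$. It satisfies $\theta(T)=1$ and $d\theta(X,\bar X)=i|v|^2$. So $[X,\bar X]\equiv-i|v|^2T$ modulo $\mathbb C\otimes N$, and (4) follows.

*The Hopf lemma.* Write $\kappa(\zeta e+J_e)=(a(\zeta),b(\zeta))$. Normalize so that $a_0=a(1)$ and $b_0=b(1)$ are unit vectors. The function $\chi(\zeta)=a_0f(\zeta e)b_0^*$ maps the disc into itself. Harnack's inequality gives $1-\operatorname{Re}\chi(\rho)\ge c(1-\rho)$ for some $c>0$.

For $\rho<1$ near 1 we have $a(\rho)f(\rho e)=b(\rho)$. Hence
$$1-\chi(\rho)=(b_0-b(\rho))b_0^*+(a(\rho)-a_0)f(\rho e)b_0^*.$$
Divide by $1-\rho$ and use $f(\rho e)b_0^*\to a_0^*$. The limit is $b'(1)b_0^*-a'(1)a_0^*=h(\kappa)$. So $h(\kappa)\ge c>0$. ∎

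## 4. Necessity of the conditions in the table

For $0\ne\kappa\in K$ put $N_1=\ker\alpha(\cdot)\kappa$ and $N_2=\ker\beta(\cdot)\kappa$. By (4), these are the kernels of two semidefinite forms whose sum is a positive multiple of the inner product. So they are orthogonal. By (3), Lemma 1 applies to them. Also
$$r'\ge k+p-\dim N_1,\qquad s'\ge k+p-\dim N_2.\tag{5}$$

**Type I targets.** Since $k\ge1$, Lemma 1 and (5) give the first column.

For targets of type II or III, the bundle $K$ is $j$-invariant, and
$$j\alpha(v)\kappa=\beta(v)j\kappa,\qquad j\beta(v)\kappa=\alpha(v)j\kappa.\tag{6}$$
Replacing $\kappa$ by $j\kappa$ therefore exchanges $N_1$ and $N_2$.

**Type III targets.** Choose $\kappa=j\kappa\ne0$. Then $N_1=N_2=0$, so $m\ge p+1$. This is the third column.

For the second column we refine the count. Let $U\subset E_+$ be the span of $\alpha(N)K$, and let $\kappa_1,\dots,\kappa_k$ be a basis of $K$. By (3),
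$$g(t)^*g(t')\alpha(v)=\alpha(\varphi_t\varphi_{t'}v).$$
So the kernel of $(v_i)\mapsto\sum\alpha(v_i)\kappa_i$ is an $\mathcal A$-submodule of $N^k$. The same holds for $\beta$.

If $\Omega$ is of type III, V or VI, this submodule has the form $N\otimes S$ with $S\subset\mathbb C^k$. A nonzero element of $S$ would give some $\kappa\neq0$ with $N_1=N$, contrary to Lemma 1. Hence $\dim U=kp$, and
$$r'\ge k(p+1).\tag{7}$$

If $\Omega=\mathrm I_{r,s}$ with $s\ge3$, the submodule has the form $(N'\otimes S')\oplus(N''\otimes S'')$. Using Lemma 1, put
$$K'=\{\kappa:\alpha(N')\kappa=0\}=\{\kappa:\beta(N'')\kappa=0\},$$
$$K''=\{\kappa:\alpha(N'')\kappa=0\}=\{\kappa:\beta(N')\kappa=0\}.$$
Let $d',d''$ be their codimensions in $K$. Since $K'\cap K''=0$, we obtain
$$\begin{gathered}d'+d''\ge k,\\ r'\ge k+d''(r-1)+d'(s-1),\qquad s'\ge k+d''(s-1)+d'(r-1).\end{gathered}\tag{8}$$

**Type II targets.** Now $k$ is even, since $j^2=-1$. For sources III, V and VI, use (7). For $\mathrm{II}_n$, use (5). For $\mathrm I_{r,s}$ with $s\ge3$, the map $j$ exchanges $K'$ and $K''$. Therefore
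$$d'=d''\ge k/2,\qquad m\ge k+d'(r+s-2)\ge r+s.\tag{9}$$

For $\mathrm{IV}_n$, including $\mathrm I_{2,2}$, consider the antilinear map $2jg(\frac12)$. By (3) and (6) it sends $\alpha(v)\kappa$ to $\alpha(\bar v)j\kappa$. So it preserves $U$ and has square $-1$ there. Thus $\dim U$ is even, and it is at least $(n-2)/2$ by Lemma 1. Hence $m\ge2+2\lceil(n-2)/4\rceil$, as required.

## 5. Constructions and the remaining targets

The constructions use classical models. The point is that they attain the bounds of §4.

The partial Cayley transform at $e$ identifies $\Omega$, after rescaling $w$, with the Siegel domain of the third kind ([L, §10], [Sa, Ch. III])
$$\{(w,v,t)\in\mathbb C\times N\times\Omega_e:\ \operatorname{Re}w>\operatorname{Re}((1+\varphi_t)^{-1}v\,|\,v)\}.\tag{10}$$

Let $\tilde\Omega$ be a second domain. Suppose $\sigma:N\to\tilde N$ and $\tau:J_e\to\tilde J_{\tilde e}$ are linear isometries, for the Hilbert and spectral norms respectively, with $\tilde\varphi_{\tau(t)}\sigma=\sigma\varphi_t$. The map $(w,v,t)\mapsto(w,\sigma v,\tau(t))$ is linear and injective. The preimage under it of the model of $\tilde\Omega$ is the model of $\Omega$. It is therefore a proper embedding. We apply this twice.

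- In an orthonormal basis, $\varphi_tv=\tau(t)\bar v$ with $\tau(t)$ symmetric and $\|\tau(t)\|=\|t\|$. This gives a proper map $\iota:\Omega\to\mathrm{III}_{p+1}$ for every $\Omega$.
- For $\mathrm{II}_n$, take $\sigma(b_1,b_2)=(b_2^\top,b_1)$ and $\tau(t)=t$. This gives a proper map $\mathrm{II}_n\to\mathrm I_{n-1,n-1}$.

Next, $\mathrm{IV}_n$ is the tube over the cone $\{x_1>0,\ x_0x_1>|u|^2\}$, where $u\in\mathbb R^{n-2}$. The tubes over the positive cones of $\operatorname{Herm}_q(\mathbb F)$ are $\mathrm I_{q,q}$ for $\mathbb F=\mathbb C$, $\mathrm{II}_{2q}$ for $\mathbb F=\mathbb H$, and VI for $\mathbb F=\mathbb O$ with $q=3$. If $\mathbb R^{n-2}\subset\mathbb F^{q-1}$, the matrix
$$\begin{pmatrix}x_0&u\\u^*&x_1I_{q-1}\end{pmatrix}$$
is positive definite exactly on that cone. Complexifying gives a proper map of tubes. This realizes the row IV, and gives $\mathrm{IV}_n\to\mathrm{VI}$ for $n\le18$.

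The inclusions $\mathrm{III}_m\subset\mathrm I_{m,m}$ and $\mathrm I_{r,s}\subset\mathrm{II}_{r+s}$, together with padding by zeros, give the remaining entries of the table.

Tsai's theorem handles targets of type IV or V, and the target VI when $\operatorname{rank}\Omega\ge3$. It remains to consider maps from rank 2 domains to VI. A proper map $\mathrm{IV}_n\to\mathrm{VI}$ can be composed with $\iota:\mathrm{VI}\to\mathrm{III}_{17}$, so $n\le18$. The domains $\mathrm{II}_5$, V and $\mathrm I_{2,6}$ embed totally geodesically in VI [I]. The next lemma therefore completes the proof of Theorem A.

**Lemma 4.** If $f:\mathrm I_{2,s}\to\mathrm{VI}$ is proper and $s\ge3$, then $s\le6$.

*Proof.* The boundary of VI consists of three automorphism orbits, whose faces are copies of $\mathrm{IV}_{10}$, discs and points. Each orbit has a nonempty relatively open subset of finite points in the model (10). The map $\iota$ is holomorphic near these points.

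The finite boundary points with $\|t\|<1$ form an open subset of the first orbit. This subset is the union of the faces
$$\{(i\vartheta+(u+\varphi_tu|u),\ u+\varphi_tu,\ t):t\in\mathrm{IV}_{10}\},\qquad\vartheta\in\mathbb R,\ u\in\mathbb C^{16}.$$
The map $\iota$ sends each of them into the corresponding face $\mathrm{III}_{16}$ of $\mathrm{III}_{17}$ by the totally geodesic spin embedding $\tau$. The singular values of $\tau(x)$ are the two spectral values of $x$, each repeated eight times. So $\tau(x)$ is singular exactly when $x$ lies on the null quadric cone of $\mathbb C^{10}$.

For almost every $e$, the radial limit $f_e:\mathbb B^{s-1}\to\partial\mathrm{VI}$ exists and takes values in one face. One orbit contains $f_e(0)$ for a set of $e$ of positive measure. Choose a point of this orbit in the support of the resulting measure, and move it by an automorphism of VI into the open subset described above. We can then choose $e$ good for $\iota\circ f$ such that $f_e(0)$ is a finite point, with $\|t\|<1$ if it lies in the first orbit. Near $0$ we have $(\iota\circ f)_e=\iota\circ f_e$.

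Apply Proposition 3 to $\iota\circ f$, with $\kappa=j\kappa\neq0$. Both $\alpha(\cdot)\kappa$ and $\beta(\cdot)\kappa$ are injective, and
$$dg_0(t)\,\alpha(v)\kappa=\beta(\varphi_tv)\kappa,$$
where $\varphi_t$ now refers to $\mathrm I_{2,s}$. Hence $dg_0$ is injective. Also every $dg_0(t)$ is singular, because $\operatorname{rank}\varphi_t\le2<s=p$.

Injectivity forces the face containing $f_e(0)$ to be a copy of $\mathrm{IV}_{10}$. Up to automorphisms, which preserve the ranks of tangent vectors, we then have $g=\tau\circ\tilde f$ with $\tilde f:\mathbb B^{s-1}\to\mathrm{IV}_{10}$ and $\tilde f(0)=0$. The image of $d\tilde f_0$ is an $(s-1)$-dimensional linear subspace of the null cone in $\mathbb C^{10}$. Thus $s-1\le5$. ∎

## 6. Proof of Theorem B

### Sharpness

Let $X$ and $Y$ be contractions. Write $X=(x\ \ X')$ with first column $x$, and let $Y$ have first row $y$ and remaining rows $Y'$. Put
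$$X\star Y=\begin{pmatrix}xy&X'\\Y'&0\end{pmatrix}.$$
This matrix sends a row $(a,c')$ to $((ax,c')Y,\ aX')$. So it is a contraction, and it is strict if $X$ and $Y$ are.

Suppose $X$ and $Y$ preserve the lengths of nonzero rows $a$ and $(c_1,c')$. Choose $(\lambda,\mu)\ne0$ with $\lambda ax=\mu c_1$. Then $(\lambda a,\mu c')$ is nonzero, and $X\star Y$ preserves its length.

Hence $Z\star Z$, $Z\star Z^\top$ and $Z^\top\star Z^\top$ are proper maps with the three target sizes in (a). Compare Seo's generalized Whitney maps [Se]. Each sends $\zeta E_{11}$ to $\zeta^2E_{11}$, whereas diagonal maps are immersions. Padding by zeros proves sharpness in (a). Composing $Z\star Z$ with $\mathrm I_{2r-1,2s-1}\subset\mathrm{II}_{2(r+s)-2}$ proves it in (b). Restricting this map to symmetric matrices proves it in (c).

### A linearization lemma

Let $L$ be a holomorphic rank $l$ subbundle of the trivial bundle with fibre $E'$, over an open set of projective space. Let $\kappa(x):\mathbb C^l\to E'$ be a frame. Call $L$ *nondegenerate* at $x$ if $X\otimes\eta\mapsto d\kappa_x(X)\eta\bmod L(x)$ is injective on $T_x\otimes\mathbb C^l$. Consider the condition
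$$d^2\kappa_x(X,X)\mathbb C^l\subset L(x)+d\kappa_x(X)\mathbb C^l.\tag{11}$$
It depends only on $x$ and the projective line in direction $X$. For nondegenerate $L$, it is the vanishing of minors that are holomorphic in $x$ and polynomial in $X$.

**Lemma 5.** Let $L$ be nondegenerate near $0\in\mathbb C^d$. Suppose that for each small $x\neq0$, (11) holds for all $X$ in some subspace of dimension at least 2 containing $x$. Then $L(x)=S((1,x)\otimes\mathbb C^l)$ near $0$, for an injective linear map $S$.

*Proof.* Along each line through $0$, (11) says that the span of $\kappa$ and its first derivative is constant. Identify $L(0)\oplus\operatorname{im}d\kappa_0$ with $\mathbb C^l\oplus(\mathbb C^d\otimes\mathbb C^l)$. Then $L(x)$ is the graph of a map $\eta\mapsto x\otimes\lambda(x)\eta$.

Each $x_i\lambda(x)$ is holomorphic. Since $d\ge2$, so is $\lambda$, and $\lambda(0)=1$. With $\mu=\lambda^{-1}$ we get the frame $\eta\mapsto(\mu(x)\eta,x\otimes\eta)$.

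For $X$ independent of $x$, (11) now reads $d^2\mu_x(X,X)=0$. Letting $X\to x$ within the given subspace yields $d^2\mu_x(x,x)=0$. So all homogeneous parts of $\mu$ of degree at least 2 vanish. ∎

### Rigidity

Let $f$ be proper, and assume the numerical condition in (a), (b) or (c). In case (c) put $r=s=n$. Let $E=\mathbb C^r\oplus\mathbb C^s$ be the Hermitian space of the source.

Write $e=u^*w$ with unit rows $u,w$, taking $w=\bar u$ in case (c). For $y=z+J_e$ put
$$\pi(y)=[u,uz],\qquad\pi'(y)=[wz^*,w]\qquad\text{in }\mathbb PE.$$
The map $\pi$ is holomorphic and $\pi'$ is antiholomorphic. They restrict to open maps from $C_z$ onto $\mathbb P\Gamma(z)$ and $\mathbb P\Gamma(z)^\perp$. On $M$ both equal $[\xi]$, where $\xi=(u,w)$.

In type I, $\pi$ identifies $M$ with the null hyperquadric $Q\subset\mathbb PE$. Differentiating shows that $T^{0,1}Q$ is spanned by the $\bar\partial_b$ with $b\in N'$ and the $\partial_c$ with $c\in N''$. In type III, $\pi$ is an open embedding, $\pi'=j\pi$, and $M$ is the real projective space of $j$.

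**Step 1. A subbundle $L\subset K$ extends holomorphically to an open set of $\mathbb PE$.** It has rank $l=1$ in cases (a) and (b), and rank $l=2$ in case (c).

*Case (a).* If $s\ge3$ and $k\ge2$, then (8) shows that $(r',s')$ is at least $(2r,2s)$, $(r+s,r+s)$ or $(2s,2r)$. This is excluded. If $r=s=2$, then $\min(r',s')\le2$, and (5) excludes $k\ge2$. So $k=1$.

By (5), $N_1=N_2=0$ is excluded too. Transposing $f$ exchanges $N_1$ and $N_2$ and preserves the hypothesis. So we may assume $(N_1,N_2)=(N',N'')$ on a set of positive measure. By analyticity, $L=K$ is then a CR line bundle on an open subset of $Q$. Being real-analytic, it extends holomorphically.

*Case (b).* By (9), $d'=d''=1$ and $k=2$. Thus $L=K'$ is a real-analytic line bundle near a good point, and $K=L\oplus jL$. For a frame $\kappa$ of $L$ and a section $\bar X$ of $T^{0,1}Q$, write $\bar X\kappa\equiv\lambda(\bar X)j\kappa\bmod L$. Since $T^{0,1}Q$ is closed under brackets,
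$$\lambda(\bar Y)\bar X(j\kappa)-\lambda(\bar X)\bar Y(j\kappa)\in K.$$
The map $\bar X\mapsto\bar X(j\kappa)=j(X\kappa)\bmod K$ is injective by (4). As $p\ge2$, this forces $\lambda=0$. So $L$ is CR and extends.

*Case (c).* By (7), $k=2$. Take $L=K$, which extends by total reality. Choose a frame of the form $(\kappa_1,j\kappa_1)$ on $M$.

In all cases let $\kappa(x):\mathbb C^l\to E'$ be the extended frame, viewed as homogeneous of degree 0 in $x\in E$. The holomorphic extensions to $\mathcal Y$ of $\kappa|_M$ and $(\kappa|_M)^\flat$ are $\kappa\circ\pi$ and $(\kappa\circ\pi')^\flat$. So Proposition 2(iii) gives, for $y$ near a good point,
$$L(\pi y)\subset\Gamma(f(z)),\qquad L(\pi'y)\subset\Gamma(f(z))^\perp\qquad(z\in y\cap\Omega).\tag{12}$$
The same holds with $W_t$ when $y\in C_{e+t}$.

In case (b), let $\Lambda$ be the span of all the $L(x)$. By (12), $\langle\kappa(x),j\kappa(x')\rangle=0$ when $x=\pi y$ and $x'=\pi y'$ with $y,y'$ in a common $C_z$, $z\in\Omega$. Since $r\ge2$, these pairs fill an open set. Hence
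$$\Lambda\perp j\Lambda,\qquad\Lambda\cap K=L.\tag{13}$$
For the second assertion, note that $j\kappa\in\Lambda$ would give $\langle T\kappa,\kappa\rangle=0$, contrary to Proposition 3.

**Step 2. At good points, $L$ is nondegenerate and (11) holds for $X\in\xi^\perp$.**

Write $\xi^\perp=\mathbb C\xi\oplus E_0$ with $E_0=u^\perp\oplus w^\perp$, of signature $(r-1,s-1)$. For $t\in\Omega_e$ let $P_t\subset E_0$ be its graph. Then $\Gamma(e+t)=\mathbb C\xi\oplus P_t$ and $\Gamma(e+t)^\perp=\mathbb C\xi\oplus P_t^\perp$, with $P_t^\perp$ taken in $E_0$.

Expand into homogeneous parts:
$$\kappa(\xi+X)=\kappa(\xi)+\psi_1(X)+\psi_2(X)+\cdots\qquad(X\in E_0).$$
By the boundary form of (12), $\psi_i(X)$ has image in $W_t$ for $X\in P_t$, and in $W_t^\perp$ for $X\in P_t^\perp$. Every positive vector lies in some $P_t$, and every negative vector in some $P_t^\perp$. In particular the $\psi_i$ take values in $K^\perp$, and we regard them modulo $K$.

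The pairs $(X,\bar Y)$ with $X\in P_t$ and $Y\in P_t^\perp$ contain a nonempty open subset of the irreducible quadric $\langle X,Y\rangle=0$. So $\langle X,Y\rangle$ divides each $\langle\psi_i(X)\eta,\psi_{i'}(Y)\eta'\rangle$. In particular,
$$\langle\psi_1(X)\eta,\psi_1(Y)\eta'\rangle=\langle X,Y\rangle\,h_1(\eta,\eta').$$
The form $h_1$ is positive definite. Indeed, on $P_0$ the map $\psi_1(\cdot)\eta$ is given by $\alpha(\cdot)\kappa\eta$, restricted to $N''$ in type I, and this is injective for $\eta\ne0$.

Next, there is a linear map $\ell:E_0\to\operatorname{End}\mathbb C^l$ with
$$\langle\psi_2(X)\eta,\psi_1(Y)\eta'\rangle=\langle X,Y\rangle h_1(\ell(X)\eta,\eta').$$
So $\omega(X)=\psi_2(X)-\psi_1(X)\ell(X)$ is the component of $\psi_2(X)$ orthogonal to $\operatorname{im}\psi_1$. For a Hermitian form $R$ on $E_0\otimes\mathbb C^l$,
$$\langle\omega(X)\eta,\omega(Y)\eta'\rangle=\langle X,Y\rangle\,R(X\otimes\eta,Y\otimes\eta').\tag{14}$$
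Comparing signs on $P_t$ and $P_t^\perp$ shows that $R(X\otimes\eta,X\otimes\eta)\ge0$ for all $X$ and $\eta$.

Suppose $R\ne0$. We claim that $R_\nu=R(\nu\otimes\cdot,\nu\otimes\cdot)$ is positive definite for some null vector $\nu$. For $l=1$ this holds because null vectors span $E_0$. In case (c), the vectors $\nu=j\nu$ are null and span $E_0$, so $R_\nu\ne0$ for one of them. By our choice of frame, $j\omega(X)\eta=\omega(jX)j_0\eta$, where $j_0$ is the standard quaternionic structure on $\mathbb C^2$. Hence $R_\nu$ is $j_0$-invariant, so it is a positive multiple of the standard form. This proves the claim.

Let $\omega(\cdot,\cdot)$ be the symmetric polarization of $\omega$. Polarizing (14) gives
$$\begin{aligned}4\langle\omega(\nu,X)\eta,\omega(\nu,Y)\eta'\rangle={}&\langle X,Y\rangle R_\nu(\eta,\eta')+\langle\nu,Y\rangle R(X\otimes\eta,\nu\otimes\eta')\\&+\langle X,\nu\rangle R(\nu\otimes\eta,Y\otimes\eta').\end{aligned}$$
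For this form on $E_0\otimes\mathbb C^l$, the subspace $\nu\otimes\mathbb C^l$ is isotropic and pairs perfectly with $(E_0/\nu^\perp)\otimes\mathbb C^l$. The induced form on $(\nu^\perp/\nu)\otimes\mathbb C^l$ is $\langle\cdot,\cdot\rangle\otimes R_\nu$. So the form is nondegenerate, of signature $(l(r-1),l(s-1))$.

Adding $\operatorname{im}\psi_1$, we obtain a nondegenerate subspace $H\subset K^\perp/K$ of signature $(2l(r-1),2l(s-1))$. This contradicts the hypothesis in each case.

- In (a), it gives $(r',s')\ge(2r-1,2s-1)$.
- In (b), $H\perp jH$ by (13), so $m-2\ge2(r+s-2)$.
- In (c), it gives $m-2\ge4(n-1)$.

Thus $R=0$. Since $W_t/K$ is definite, $\omega$ vanishes on every $P_t$, and so identically. This proves (11) for $X\in\xi^\perp$. In case (b) we use (13) here to replace $K$ by $L$.

Finally, $\psi_1$ is injective on $(\xi^\perp/\xi)\otimes\mathbb C^l$. The induced map $(E/\xi^\perp)\otimes\mathbb C^l\to E'/K^\perp$ is injective because $h>0$. So $L$ is nondegenerate.

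**Step 3. $L$ is linear.** By continuity and total reality of $M$, (11) holds for $x=\pi y$ and $X\perp\pi'y$, for all $y$ near a good point.

In type I, fix $x$ and vary $y$ in $\pi^{-1}(x)$. The hyperplanes $(\pi'y)^\perp$ sweep out a set with nonempty interior. So (11) holds for all $X$.

In type III, we have (11) whenever $\varpi(x,X)=0$, where $\varpi=\langle\cdot,j\cdot\rangle$ is the symplectic form. Restrict $L$ to the hyperplane $\varpi(x_0,\cdot)=0$, with affine coordinates $x=x_0+x'$ centred at $x_0$. There (11) holds whenever $\varpi(x',X)=0$. These $X$ form a space of dimension at least $2n-3\ge2$ containing $x'$. By Lemma 5, $L$ is linear on this hyperplane, so (11) holds in all directions tangent to it. As $x_0$ varies we obtain an open set of hyperplanes. So again (11) holds for all $X$.

In every case, Lemma 5 now shows that $L$ is linear. Fixing $\eta\ne0$ gives an injective linear map $S:E\to E'$ with $Sx\in L(x)$.

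**Step 4. Conclusion.** By (12) and analytic continuation,
$$S\Gamma(Z)\subset\Gamma(f(Z)),\qquad S(\Gamma(Z)^\perp)\subset\Gamma(f(Z))^\perp\qquad(Z\in\Omega).$$
The divisibility argument of Step 2 gives $\langle Sx,Sy\rangle=c\langle x,y\rangle$. Here $c>0$ because $\Gamma(f(Z))$ is positive definite. Normalize $c=1$. Then
$$\Gamma(f(Z))=S\Gamma(Z)\oplus\big(\Gamma(f(Z))\cap(SE)^\perp\big).$$
In adapted orthonormal bases this reads $f(Z)=\operatorname{diag}(Z,f_2(Z))$, which proves (a).

In (b) and (c), the symmetric form $\langle Sx,jSy\rangle$ vanishes when $x=y$ is positive, so it vanishes identically. Thus $E_1=SE\oplus jSE$ is an orthogonal sum, and it is nondegenerate and $j$-invariant. As before,
$$\Gamma(f(Z))=S\Gamma(Z)\oplus jS(\Gamma(Z)^\perp)\oplus\big(\Gamma(f(Z))\cap E_1^\perp\big).$$
Choose an orthonormal basis of $\Gamma(f(0))$ adapted to this sum, and use its image under $j$ as a basis of $\Gamma(f(0))^\perp$. This change of basis is an automorphism of $\mathrm{II}_m$. Up to signs of basis vectors, the first two summands form the graph of $\left(\begin{smallmatrix}0&Z\\-Z^\top&0\end{smallmatrix}\right)$. So $f$ is diagonal. ∎
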